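\documentclass[a4paper, 10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsfonts, amssymb, amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ra}{\rightarrow}
\newcommand{\ty}{\mathbf{t}}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}

\title[Special fibres of deformation rings]{On the special fibres of potentially semistable deformation rings for $\GL_2(\mb{Q}_p)$}
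\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We study the non-reduced structure of the special fibres of the potentially semistable deformation rings of a two-dimensional mod $p$ representation of $G_{\mb{Q}_p}$. For every $p$ and every residual representation, we prove that the special fibre of the crystalline ring of weight $k$ lies between two infinitesimal neighbourhoods of a fixed reduced scheme, both of order proportional to $\sqrt{k}$. A square root law holds also for any fixed inertial type, uniformly in supercuspidal types, and up to a logarithm for all types. We deduce a quadratic bound, with optimal exponent, for the weights in which an infinitesimal deformation in characteristic $p$ has a crystalline lift.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\bar{\rho}: G_{\mb{Q}_p} \ra \GL_2(\mb{F})$ be a continuous representation over a finite field of characteristic $p$. Kisin constructed in \cite{ki1} the rings which parametrise the potentially semistable lifts of $\bar{\rho}$ with given Hodge-Tate weights and inertial type. Breuil and M\'ezard predicted the multiplicities of their special fibres (see \cite{bm}), and this prediction is now a theorem of Kisin, Pa\v{s}k\={u}nas, Hu-Tan and Tung. It determines each special fibre as a cycle. It leaves open the problem of understanding the special fibre as a scheme, and as soon as the weight is large this scheme is very far from reduced. Indeed, in weight $k$ its support does not move, while its length at each generic point grows linearly with $k$.

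The first question to ask about such a scheme is how thick it is. The support has codimension two in the space of all deformations with fixed determinant. Hence the multiplicities show only that the order of nilpotence at a generic point is somewhere between a multiple of $\sqrt{k}$ and a multiple of $k$: the ideal could resemble $(x,y)^{\sqrt{k}}$ or it could resemble $(x,y^k)$. We know of no better upper bound in the literature. There is a global counterpart of the question, which concerns the nilpotence of Hecke operators on modular forms mod $p$. There Nicolas and Serre found the exponent $1/2$ for $p=2$ in level one (see \cite{ns}), Medvedovsky obtained exponents smaller than $1$ in cases of genus zero (see \cite{me}), and the computations of \cite{me} and \cite{bs} point to $1/2$ for $p=3$ and $p=5$.

In this article we answer the local question. Let $A$ be the universal ring of lifts of $\bar{\rho}$ to $\mb{F}$-algebras with determinant $\det \bar{\rho}$. Call $k \geq 2$ admissible if $\det \bar{\rho}$ agrees on inertia with the $(k-1)$-th power of the mod $p$ cyclotomic character. For such $k$ let $A/\mf{a}_k$ be the special fibre of the crystalline deformation ring with Hodge-Tate weights $\{0,k-1\}$ and fixed determinant. Let $\mf{n} \subset A$ be the radical ideal which defines the union of the Breuil-M\'ezard cycles. We prove the following two results, with no assumption on $p$ or on $\bar{\rho}$.
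\newline
\newline
(1) There are constants $c, C>0$ such that for all admissible $k$
$$\mf{n}^{\lceil C\sqrt{k}\, \rceil} \subset \mf{a}_k \subset \mf{n}^{\lfloor c \sqrt{k} \rfloor}.$$
In particular, the nilradical of $A/\mf{a}_k$ has order of nilpotence comparable to $\sqrt{k}$. More generally, if the special fibre of a potentially semistable ring of $\bar{\rho}$ with distinct Hodge-Tate weights has large multiplicity $e$, then the order of nilpotence of its nilradical lies between $c\sqrt{e}$ and $C\sqrt{e}\log e$. The logarithm is not needed if the type is fixed or supercuspidal (see Theorem \ref{main} and Corollary \ref{nilp}).
\newline
\newline
(2) Let $B$ be an artinian local $\mb{F}$-algebra with $\mf{m}_B^j=0$. Every lift of $\bar{\rho}$ to $B$ with determinant $\det \bar{\rho}$ comes from a crystalline representation of weight $k$ over a finite flat $\mb{Z}_p$-algebra, for every admissible $k \geq Cj^2$. The exponent $2$ cannot be lowered (see Corollary \ref{lift}).
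\newline
\newline
The second result should be compared with the Zariski density of crystalline points, due to Colmez and Kisin (see \cite{co}, \cite{ki3}) and in general to B\"ockle, Iyengar and Pa\v{s}k\={u}nas (see \cite{bip2}). That theorem uses all weights together and gives no bound.

Let us describe the proof. As in \cite{pa2}, we use a projective object in a category of representations of $\GL_2(\mb{Q}_p)$ to attach a module $M(\Theta)$ to each lattice $\Theta$ in a locally algebraic representation. The difficulty is that an element of the deformation ring can kill the reduction of a faithful module without vanishing on the special fibre. Fitting ideals allow us to pass from the module to the ring, but they multiply the exponent by the number of generators. We thus need a lattice with two properties at once: the reduction of $M(\Theta)$ should be killed by a small power of $\mf{n}$, and $M(\Theta)$ should have few generators.

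We take the lattice in $\Sym^{k-2}$ generated by a highest weight vector of a \emph{non-split} torus. Its dual consists of polynomials which are integral on a disc in a quadratic extension of $\mb{Q}_p$. Such a disc contains $p^{2s}$ subdiscs of relative radius $p^{-s}$, and this is the origin of the square root. The number of generators is bounded because an irreducible mod $p$ representation of $\GL_2(\mb{Q}_p)$ has few vectors fixed by a non-split torus. This gives the first inclusion in (1). The second follows from it, from the Breuil-M\'ezard formula and from commutative algebra.

The idea of exchanging weight for level by a suitable choice of a lattice, and of conjugating $K_0(p^{2m})$ into a group of level $p^m$, is due to Marshall (see \cite{ma}), who worked with the split torus in order to bound dimensions of spaces of automorphic forms. Invariants of mod $p$ representations under the corresponding subgroups were studied by Morra in \cite{mo} and by Hu in \cite{hu}. Non-split tori are used to study Gelfand-Kirillov dimensions in \cite{zh}. We give a direct proof of the estimate which we need.

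\section{Deformation rings}

In this section we fix the notation and collect what is known about special fibres as cycles.

\subsection{Notation}

Let $L$ be a finite extension of $\mb{Q}_p$ with ring of integers $\mc{O}$, uniformiser $\varpi$ and residue field $\mb{F}$. We assume that $L$ contains all quadratic extensions of $\mb{Q}_p$ and that the constituents of $\bar{\rho}$ are absolutely irreducible. Every two-dimensional inertial type is defined over $\mb{Q}_p(\mu_{(p^2-1)p^n})$ for some $n$. Hence we can enlarge $\mb{F}$ once, and afterwards let $L$ vary with the type while $\mb{F}$ stays fixed. Enlarging $\mb{F}$ does not affect inclusions between the ideals we consider.

Let $I_p \subset G_{\mb{Q}_p}$ be the inertia group, $\varepsilon$ the cyclotomic character, which has Hodge-Tate weight $1$, and $\omega$ its reduction. We identify characters of $G_{\mb{Q}_p}$ with unitary characters of $\mb{Q}_p^{\times}$. Put $G = \GL_2(\mb{Q}_p)$, $K = \GL_2(\mb{Z}_p)$ and $K_m = 1+p^mM_2(\mb{Z}_p)$, and let $K_0(p^n) \subset K$ consist of the matrices which are upper triangular modulo $p^n$.

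For a lift $\psi : G_{\mb{Q}_p} \ra \mc{O}^{\times}$ of $\det \bar{\rho}$, let $R^{\psi}$ be the framed deformation ring of $\bar{\rho}$ with determinant $\psi$. The ring $A = R^{\psi}/\varpi$ does not depend on $\psi$.

\begin{prop} \label{normal} The ring $A$ is a normal domain of dimension $6$.
\end{prop}
\begin{proof} See Theorem 1.5 in \cite{bip1}.
\end{proof}

By a Hodge type we mean a triple $\ty = (a,b,\tau)$ together with a choice of one of the conditions ``potentially crystalline'' and ``potentially semistable''. Here $a<b$ are integers and $\tau$ is a two-dimensional inertial type, such that $\varepsilon^{a+b}\det \tau$ lifts $\det \bar{\rho}|_{I_p}$. We call $\tau$ supercuspidal if it extends to an irreducible representation of the Weil group.

Choose $\psi$ with $\psi|_{I_p} = \varepsilon^{a+b} \det \tau$. Let $R_{\ty}$ be the reduced $\mc{O}$-flat quotient of $R^{\psi}$ whose $\bar{\mb{Q}}_p$-points are the lifts of type $\ty$. By \cite{ki1} it is zero or equidimensional of relative dimension $4$. We write
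$$R_{\ty}/\varpi = A/\mf{a}_{\ty}.$$
Twisting by a character with trivial reduction induces the identity on $A$. Hence $\mf{a}_{\ty}$ does not depend on $\psi$, and it does not change when we add $p-1$ to both $a$ and $b$.

Let $\sigma(\tau)$ be the irreducible representation of $K$ attached to $\tau$ by Henniart in the appendix to \cite{bm}. For scalar $\tau$ it is a character in the potentially crystalline case and a twist of the Steinberg representation of $\GL_2(\mb{F}_p)$ in the potentially semistable case. We put
$$V_{a,b} = \Sym^{b-a-1}L^2 \otimes {\det}^a, \qquad d(\ty) = (b-a)\dim \sigma(\tau).$$

\subsection{Cycles}

A Serre weight $\sigma$ is the reduction of some $V_{a,b}$ with $1 \leq b-a \leq p$. Let $\mc{W}$ be the finite set of Serre weights for which $\omega^{a+b} = \det \bar{\rho}|_{I_p}$. For $\sigma \in \mc{W}$ let $\mf{a}_{\sigma}$ be the ideal attached to the crystalline type with weights $(a,b)$. Let $m_{\sigma}(\ty)$ be the multiplicity of $\sigma$ in the reduction of $\sigma(\tau) \otimes V_{a,b}$.

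\begin{theo} \label{bm} For every Hodge type $\ty$ there is an equality of $4$-dimensional cycles on $\Spec A$
$$Z(A/\mf{a}_{\ty}) = \sum_{\sigma \in \mc{W}} m_{\sigma}(\ty) Z(A/\mf{a}_{\sigma}).$$
\end{theo}
\begin{proof} This is the Breuil-M\'ezard conjecture, proved in \cite{ki2}, \cite{pa2}, \cite{ht}, \cite{pa3}, \cite{tu1} and \cite{tu2}. For the formulation with cycles see \cite{eg1} and Chapter 8 of \cite{eg2}. To pass from the version in which the determinant is not fixed to ours, one pulls back along the faithfully flat map given by twisting with the universal unramified character.
\end{proof}

\begin{defi} We let $\mf{n} \subset A$ be the radical of $\prod_{\sigma \in \mc{W}} \mf{a}_{\sigma}$.
\end{defi}

The minimal primes of $\mf{n}$ have height $2$ by Proposition \ref{normal}. For a fixed type, the growth of $m_{\sigma}(\ty)$ was determined in \cite{ro}. We need an estimate which is uniform in the type.

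\begin{lemm} \label{length} There are constants $c_1, C_1, d_0 > 0$, depending only on $\bar{\rho}$, with the following property. If $d(\ty) \geq d_0$, then $\mf{n}$ is the radical of $\mf{a}_{\ty}$ and for every minimal prime $\mf{p}$ of $\mf{n}$
$$c_1 d(\ty) \leq \length (A_{\mf{p}}/\mf{a}_{\ty}A_{\mf{p}}) \leq C_1 d(\ty).$$
\end{lemm}
\begin{proof} Let $g \in K$ be a non-central element of finite order prime to $p$. We identify roots of unity with complex numbers. If $\alpha \neq \beta$ are the eigenvalues of $g$, its trace on $V_{a,b}$ has absolute value at most $2/|\alpha - \beta|$.

The representation $\sigma(\tau)$ either has dimension at most $p$, or is induced from a representation of dimension at most $p$ of a subgroup $J$ of one of the following kinds (see the appendix to \cite{bm}). The first is $K_0(p^n)$. The second is $\mc{O}_E^{\times}K_r$ with $E$ unramified quadratic and $r \geq 1$. The third, which comes from a ramified quadratic field, is pro-$p$ modulo the centre. In the first case the fixed points of $g$ on $K/J$ are its eigenlines modulo $p^n$. In the second case they are the embeddings of $\mc{O}_E/p^r$ into $(\mb{Z}/p^r)[g]$. In the third case there are none. So $g$ has at most two fixed points, and its trace on $\sigma(\tau)$ has absolute value at most $2p$.

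Thus the Brauer character of $\sigma(\tau) \otimes V_{a,b}$ is bounded in terms of $p$ outside the centre, and its central character is that of each $\sigma \in \mc{W}$. If $Q_{\sigma}$ is the projective envelope of $\sigma$ for $\GL_2(\mb{F}_p)$, the orthogonality relations give
$$m_{\sigma}(\ty) = \frac{\dim Q_{\sigma}}{|\PGL_2(\mb{F}_p)|}\, d(\ty) + O(1).$$
We conclude by Theorem \ref{bm}.
\end{proof}

\section{Vectors fixed by a torus}

In this section we prove the estimate which will bound the number of generators of our modules. Let $E$ be a quadratic field extension of $\mb{Q}_p$ or $\mb{Q}_p \times \mb{Q}_p$, with its maximal order $\mc{O}_E$ embedded in $M_2(\mb{Z}_p)$. Let $\Gamma = 1+p^u\mc{O}_E$ for some $u \geq 2$. The logarithm shows that $\Gamma$ is procyclic modulo its subgroup of scalars. Put
$$\nu(\Gamma, m) = |\Gamma \backslash \mb{P}^1(\mb{Z}/p^m)|.$$
If $E$ is a field, then $\mb{P}^1(\mb{Q}_p) = E^{\times}/\mb{Q}_p^{\times}$, so $\nu(\Gamma,m)$ is bounded in terms of $p$ and $u$. If $E$ is split, then $\nu(\Gamma,m) = O(m)$.

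\begin{prop} \label{torus} Let $\pi$ be a smooth representation of $G$ over $\bar{\mb{F}}_p$ of finite length $\ell$, with a central character. Then for $m \geq 2$
$$\dim \pi^{\Gamma K_m} \leq 5 \ell \, \nu(\Gamma,m).$$
\end{prop}
\begin{proof} We may suppose that $\pi$ is irreducible and use the classification of \cite{bl} and \cite{br}. Write $\nu = \nu(\Gamma,m)$. For a character or a principal series the dimension is at most $\nu$. For a twist of the Steinberg representation it is at most $\nu + \dim H^1(\Gamma K_m, \bar{\mb{F}}_p) \leq \nu + 4$, because every closed subgroup of the uniform group $K_2$ is generated by four elements.

Suppose that $\pi$ is supersingular. For an edge $e$ of the Bruhat-Tits tree, let $D_e \subset \pi$ be the space of invariants of the associated pro-$p$ Iwahori subgroup. For a vertex $x$, let $D_x$ be the sum of the $D_e$ over the edges at $x$. We use two known facts. Firstly, $D_e$ has dimension $2$ and $D_x$ is the direct sum of two Serre weights, each of which meets $D_e$ in a line (see \cite{br}). Secondly, $\pi$ is the quotient of $\bigoplus_x D_x$ obtained by identifying the two copies of each $D_e$ (see Theorem 10.1 in \cite{bp}).

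A Serre weight has dimension at most $p$, so its $p+1$ lines attached to the edges at $x$ are linearly dependent. They are permuted transitively, hence each of them lies in the span of the others. It follows that
\begin{equation} \label{outward} D_e \subset \sum_{e' \ni x,\ e' \neq e} D_{e'} \qquad \textrm{for each endpoint } x \textrm{ of } e. \end{equation}
Let $\mc{E}_n \simeq \mb{P}^1(\mb{Z}/p^n)$ be the set of edges joining the spheres of radius $n-1$ and $n$ around the vertex fixed by $K$. Put $\pi_m = \sum_{e \in \mc{E}_m} D_e$. By (\ref{outward}) this is the sum of the $D_x$ over the ball of radius $m-1$. The second fact then gives
$$\pi/\pi_m = \bigoplus_{e \in \mc{E}_m} Q_e,$$
where $Q_e$ is spanned by the $D_x$ with $x$ beyond $e$. By (\ref{outward}) again, $Q_e$ is the increasing union of the spaces $Q_{e,n}$ spanned by the $D_{e'}$ with $e' \in \mc{E}_n$ beyond $e$.

Pro-$p$ groups of scalars act trivially on $\pi$. For a finite-dimensional representation of a cyclic group, the invariants and the coinvariants have the same dimension, which is therefore at most the number of generators of the representation. As $\pi_m$ is generated under $\Gamma$ by $2\nu$ vectors, we get $\dim \pi_m^{\Gamma} \leq 2\nu$.

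Now let $E'$ be the unramified quadratic field and $\Gamma' = 1+p^m\mc{O}_{E'} \subset K_m$. Since $\mc{E}_n \simeq \mc{O}_{E'}^{\times}/\mb{Z}_p^{\times}(1+p^n\mc{O}_{E'})$, the group $\Gamma'$ acts transitively on the edges of $\mc{E}_n$ beyond a given $e \in \mc{E}_m$. So $Q_{e,n}$ is generated under $\Gamma'$ by two vectors, and $\dim Q_{e,n}^{\Gamma'} \leq 2$ for all $n$. Hence $\dim Q_e^{K_m} \leq 2$. The group $\Gamma$ permutes the spaces $Q_e$ with $\nu$ orbits, so $\dim (\pi/\pi_m)^{\Gamma K_m} \leq 2\nu$. Altogether $\dim \pi^{\Gamma K_m} \leq 4\nu$.
\end{proof}

\section{Lattices in locally algebraic representations}

We now construct lattices whose reduction is generated by a single vector with a large stabiliser.

\subsection{Integer-valued polynomials}

The following lemma is classical (see \cite{am}).

\begin{lemm} \label{amice} Let $F \subset L$ be an extension of $\mb{Q}_p$ with uniformiser $\varpi_F$ and residue field $\mb{F}_q$. Let $f \in L[X]$ have degree less than $q^s$ and satisfy $f(\mc{O}_F) \subset \mc{O}$. Then $f(z)$ modulo $\varpi$ depends only on $z \in \mc{O}_F$ modulo $\varpi_F^s$.
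\end{lemm}
\begin{proof} Put $\delta(X) = (X^q-X)/\varpi_F$ and let $\delta_i$ be its $i$-th iterate, with $\delta_0 = X$. If $z-z'$ has valuation $i \geq 1$, then $\delta(z)-\delta(z')$ has valuation $i-1$. Hence $(\delta_0,\dots,\delta_{s-1})$ induces a bijection $\mc{O}_F/\varpi_F^s \ra \mb{F}_q^s$. The products $\prod_{i<s} \delta_i^{n_i}$ with $0 \leq n_i < q$ have degrees $0,1,\dots,q^s-1$, and their reductions are linearly independent functions on $\mc{O}_F/\varpi_F^s$. So $f$ is a linear combination of them with coefficients in $\mc{O}$.
\end{proof}

\subsection{Choice of a lattice}

We say that a smooth representation $\pi$ of $G$ over $\bar{\mb{Q}}_p$ has type $\tau$ if it is supercuspidal, a twist of the Steinberg representation or a (possibly reducible) principal series, and if its Weil-Deligne parameter restricts to $\tau$ on $I_p$. We attach to $\tau$ a group $H = \Gamma K_r$, with $\Gamma$ as in Section 3 and $r \geq 2$, and a smooth character $\eta$ of $H$ which occurs in every $\pi$ of type $\tau$. There are three ways to do this.
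\newline
\newline
(i) For any $\tau$, choose $r \geq 2$ such that every $\pi$ of type $\tau$ has a non-zero vector fixed by $K_r$. Take $E$ unramified, $\Gamma = 1+p^r\mc{O}_E$ and $\eta = 1$.
\newline
\newline
(ii) Let $\tau$ be supercuspidal. The representations of type $\tau$ are unramified twists of each other. Let $\pi_0$ be a twist of them of minimal normalised level $h$, and put $r = \lceil h/2 \rceil + 2$. If $h = 0$, then $\pi_0$ has vectors fixed by $K_1$, and we take $E$ unramified. If $h>0$, then $\pi_0$ contains a simple stratum $(\mf{A},n,\alpha)$, which we can choose with $\mc{O}_E \subset \mf{A} \subset M_2(\mb{Z}_p)$ for the field $E = \mb{Q}_p[\alpha]$ (see Sections 13 to 15 of \cite{bh}). The associated character of $U_{\mf{A}}^{[n/2]+1} \supset K_r$ is normalised by $E^{\times}$. In both cases the abelian group $\Gamma = 1+p^2\mc{O}_E$ and the group $K_r$ have a common eigenvector, which gives $\eta$. The dimension of $\sigma(\tau)$ is $(p-1)p^h$ or $(p^2-1)p^{h-1/2}$, so $p^{2r} \leq p^6 \dim \sigma(\tau)$.
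\newline
\newline
(iii) Let $\tau$ be non-supercuspidal, so that it is given by two characters $\chi_1, \chi_2$ of $\mb{Z}_p^{\times}$. Let $p^n$ be the conductor of $\chi_1/\chi_2$ and put $r = \max(2, \lceil n/2 \rceil)$. By the theory of new vectors, there is a character of $K_0(p^{2r})$ which occurs in every $\pi$ of type $\tau$. Let $\Gamma$ be the diagonal subgroup of $K_2$. Then $\Gamma K_r$ is contained in a conjugate of $K_0(p^{2r})$, which gives $\eta$. Since $\dim \sigma(\tau) \geq p^n$, we have again $p^{2r} \leq p^6 \dim \sigma(\tau)$.
\newline
\newline
In each case $H$ is a pro-$p$ group, so $\eta$ is trivial modulo $\varpi$.

\begin{prop} \label{lattice} Let $(H,\eta)$ be as in (i), (ii) or (iii). Let $s \geq 0$ be minimal with $p^{2s} \geq b-a$ and put $m = r+s$. Then $\eta \otimes V_{a,b}$ contains an $H$-stable lattice $\Theta$ such that $\Theta/\varpi$ is generated by one vector, which is fixed by a subgroup of $H$ conjugate in $G$ to $\Gamma K_m$.
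\end{prop}
\begin{proof} The characters $\eta$ and $\det$ of $H$ are trivial modulo $\varpi$, so it is enough to treat $\Sym^n L^2$ with $n = b-a-1 < p^{2s}$. This is an irreducible representation of $H$. Hence for any non-zero vector $v$, the module $\Theta = \mc{O}[H]v$ is a lattice. An element $g \in H$ fixes the image of $v$ in $\Theta/\varpi$ if and only if $\phi(gv) \equiv \phi(v) \bmod \varpi$ for every linear form $\phi : \Theta \ra \mc{O}$.

Suppose that $E$ is a field. Then $\mb{Z}_p^2$ is a free $\mc{O}_E$-module of rank one. So there are a basis $x,y$ of $\mb{Z}_p^2$ and an element $\theta$ with $\mc{O}_E = \mb{Z}_p[\theta]$, such that $x+\theta y \in L^2$ is an eigenvector of $\mc{O}_E$. Put $v = (x+\theta y)^n$. The group $\Gamma$ multiplies $v$ by scalars congruent to $1$. Given $\phi$, consider the polynomial
$$f(z) = \phi\big((x+zy)^n\big).$$
For $\alpha, \beta \in p^r\mb{Z}_p$, the element of $K_r$ given by $x \mapsto x+\alpha y$, $y \mapsto (1+\beta)y$ sends $x+\theta y$ to $x+(\theta+\alpha+\beta\theta)y$. Hence $f$ is integral on the whole disc $\theta+p^r\mc{O}_E$. The ring $\mc{O}_E/p^s$ has $p^{2s}$ elements, so Lemma \ref{amice} shows that $f(z) \equiv f(\theta)$ for $z \in \theta+p^m\mc{O}_E$. If $g \in K_m$, then $g(x+\theta y) = w(x+zy)$ with $w \in 1+p^m\mc{O}_E$ and $z \in \theta + p^m\mc{O}_E$. Therefore $\phi(gv) = w^nf(z) \equiv \phi(v)$.

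In case (iii) let $x,y$ be the standard basis and put $v = x^n$. The polynomial $f$ defined as above is integral on $p^r\mb{Z}_p$. By Lemma \ref{amice} we have $f(z) \equiv f(0)$ for $z \in p^{r+2s}\mb{Z}_p$. So the image of $v$ is fixed by the elements of $H$ whose lower left entry is divisible by $p^{r+2s}$. Conjugation by $(\begin{smallmatrix} p^s & 0 \\ 0 & 1 \end{smallmatrix})$ takes this subgroup to $\Gamma K_{m}$.
\end{proof}

\section{The projective generator}

In this section we recall the results on the $p$-adic local Langlands correspondence which connect lattices to deformation rings. Then we compare the ideal $\mf{n}$ with an ideal defined in terms of $G$.

\subsection{Results of Pa\v{s}k\={u}nas and Tung}

Fix a lift $\psi$ of $\det \bar{\rho}$ and put $\zeta = \psi\varepsilon^{-1}$. Consider the category of locally finite smooth representations of $G$ on torsion $\mc{O}$-modules with central character $\zeta$, and its block $\mf{B}$ attached to $\bar{\rho}^{ss}$. The block has finitely many irreducible objects. Let $P$ be a projective envelope of the sum of their Pontryagin duals in the dual category (see \cite{pa1}). Let $R^{ps}$ be the universal deformation ring of the pseudo-character $\tr \bar{\rho}$ with determinant $\psi$. It is noetherian (see \cite{ch}). We denote its maximal ideal by $\mf{m}$, the universal trace by $T$, and Colmez's functor by $\check{\mathbf{V}}$. This functor is exact, and it kills precisely the objects on which $\SL_2(\mb{Q}_p)$ acts trivially.

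\begin{theo} \label{pt} (a) There is a homomorphism from $R^{ps}$ to the centre of $\mf{B}$, such that $T(g)$ acts on $\check{\mathbf{V}}$ of every object as $g+\psi(g)g^{-1}$.

(b) The ring $\End(P)$ is a finitely generated $R^{ps}$-module.

(c) The object $P$ is projective in the category of compact $\mc{O}[[K]]$-modules with central character $\zeta^{-1}$.
\end{theo}
\begin{proof} Parts (a) and (b) are Theorems 1.2 and 1.3 of \cite{pt}. For (c) see \cite{ep} and Section 5 of \cite{pa1}.
\end{proof}

We will let $\psi$ vary with the Hodge type. The ring $\bar{R}^{ps} = R^{ps}/\varpi$ does not depend on $\psi$. Neither does $\bar{P} = P/\varpi$, which is a projective envelope in the corresponding category over $\mb{F}$.

\begin{lemm} \label{indep} The action of $\bar{R}^{ps}$ on $\bar{P}$ does not depend on $\psi$. The representation $\pi_{\mf{B}}$ dual to $P/\mf{m}P$ has finite length.
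\end{lemm}
\begin{proof} The ring $\bar{R}^{ps}$ is topologically generated by the elements $T(g)$. Let $z$ be the difference of the two endomorphisms of $\bar{P}$ defined by $T(g)$ for two choices of $\psi$. By (a) we have $\check{\mathbf{V}}(z)=0$, so $\SL_2(\mb{Q}_p)$ acts trivially on the image of $z$. By (c), no non-zero vector of $\bar{P}$ is fixed by $K_2 \cap \SL_2(\mb{Q}_p)$. Hence $z=0$. The second claim holds because $\Hom(P,P/\mf{m}P) = \End(P)/\mf{m}\End(P)$ is finite by (b).
\end{proof}

\subsection{Modules attached to lattices}

Let $H \subset K$ be an open subgroup and let $\Theta$ be a continuous representation of $H$ on a finitely generated $\mc{O}$-module. Following \cite{pa2}, we consider the coinvariants
$$M(\Theta) = (P \otimes_{\mc{O}} \Theta)_H.$$
This is a compact $R^{ps}$-module, and $M(\Theta)/\mf{m}$ is dual to $\Hom_H(\Theta, \pi_{\mf{B}})$. As $\pi_{\mf{B}}$ is admissible, $M(\Theta)$ is finitely generated.

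Let $\Theta$ be a lattice and let $x$ be a $\bar{\mb{Q}}_p$-point of $R^{ps}$. By a Banach representation we mean an admissible unitary one, over a finite extension of $L$, with central character $\zeta$ and reduction in $\mf{B}$. Suppose that $R^{ps}$ acts through $x$ on a Banach representation $\Pi$ with $\Hom_H(\Theta,\Pi) \neq 0$. The dual of a unit ball of $\Pi$ is a quotient of a finite power of $P$, so $x$ lies in the support of $M(\Theta)$. Conversely, let $x$ lie in this support. The fibre of $P$ at $x$ is dual to a Banach representation of finite length, to which $\Theta$ maps non-trivially. So there is an absolutely irreducible $\Pi$ with $\Hom_H(\Theta,\Pi) \neq 0$ on which $R^{ps}$ acts through $x$.

We recall the description of these $\Pi$. For unitary characters with $\psi_1\psi_2 = \psi$, let $\Pi(\psi_1,\psi_2)$ be the continuous induction of $\psi_1 \otimes \psi_2\varepsilon^{-1}$ from the upper triangular subgroup. It is irreducible unless $\psi_2 = \psi_1\varepsilon$, its endomorphisms are scalar, and $\check{\mathbf{V}}$ sends it to one of the two characters $\psi_i$. When it belongs to $\mf{B}$, Theorem \ref{pt}(a) shows that $R^{ps}$ acts on it through $\psi_1+\psi_2$. Its constituents are called ordinary.

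\begin{theo} \label{cdp} The functor $\check{\mathbf{V}}$ gives a bijection between absolutely irreducible non-ordinary Banach representations $\Pi$ and absolutely irreducible two-dimensional representations $\rho$ of $G_{\mb{Q}_p}$ with determinant $\psi$ and trace lifting $\tr \bar{\rho}$. The representation $\Pi$ has non-zero locally algebraic vectors if and only if $\rho$ is potentially semistable with distinct Hodge-Tate weights $a<b$. In this case they form the representation $\pi \otimes V_{a,b}$, where $\pi$ is attached to the Weil-Deligne representation of $\rho$.
\end{theo}
\begin{proof} See Theorems 1.1 and 1.3 in \cite{cdp}.
\end{proof}

Here $\pi$ is supercuspidal, a twist of the Steinberg representation or a full principal series, as in 4.2. It has a vector fixed by $K$ exactly when $\rho$ is crystalline. The ring $R^{ps}$ acts on $\Pi$ through $\tr \rho$.

\begin{coro} \label{faithful} Let $\ty$ be a Hodge type, with $\psi$ chosen as in 2.1, and let $\Theta$ be a lattice given by Proposition \ref{lattice}. Then the annihilator of $M(\Theta)$ maps to zero under $R^{ps} \ra R_{\ty}$.
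\end{coro}
\begin{proof} As $R_{\ty}$ is reduced and $\mc{O}$-flat, we have to show that $\tr \rho$ lies in the support of $M(\Theta)$ for each lift $\rho$ of type $\ty$ over $\bar{\mb{Q}}_p$. If $\rho$ is irreducible, let $\Pi$ be given by Theorem \ref{cdp}. Otherwise $\tr \rho = \psi_1+\psi_2$ with $\psi_1$ and $\psi_2$ locally algebraic of weights $a$ and $b$, and we put $\Pi = \Pi(\psi_1,\psi_2)$. In both cases $\Pi$ contains $\pi \otimes V_{a,b}$ with $\pi$ of type $\tau$. Hence it contains $\eta \otimes V_{a,b}$ as a representation of $H$.
\end{proof}

\subsection{The reduced locus}

\begin{defi} We let $\mf{j} \subset \bar{R}^{ps}$ be the annihilator of the finitely generated module $\bar{P}_{K_2}$.
\end{defi}

By Lemma \ref{indep}, this ideal depends only on $\bar{\rho}$.

\begin{prop} \label{reduced} Some power of $\mf{n}$ is contained in $\mf{j}A$.
\end{prop}
\begin{proof} We have to show that $V(\mf{j}A) \subset V(\mf{n})$, and for this we are free to extend scalars. Filtering $\mb{F}[K/K_2]$ by Serre weights, we see that $V(\mf{j})$ is contained in the union of the supports of the $M(\sigma)$ with $\sigma \in \mc{W}$. The other Serre weights have the wrong central character.

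Fix $\sigma \in \mc{W}$. It is the reduction of a $K$-stable lattice $\Theta$ in some $V_{a,b}$ with $b-a \leq p$. Choose $\psi$ with $\psi|_{I_p} = \varepsilon^{a+b}$. By Theorem \ref{pt}(c), the module $M(\Theta)$ is $\mc{O}$-flat, and its reduction is $M(\sigma)$. So the support of $M(\sigma)$ is the special fibre of the closure of the set $X$ of points of characteristic zero in the support of $M(\Theta)$. By 5.2, each $x \in X$ comes from an absolutely irreducible $\Pi$ with $\Hom_K(V_{a,b},\Pi) \neq 0$.
\newline
\newline
1) Suppose that $\bar{\rho}$ is irreducible. Then $\Pi$ is non-ordinary, so by Theorem \ref{cdp} the point $x$ is the trace of a crystalline representation of weights $(a,b)$. Moreover $R^{\psi}$ is a power series ring over $R^{ps}$ (see \cite{ch}). Hence the preimage in $\Spec R^{\psi}$ of the closure of $X$ is $\mc{O}$-flat, and all its $\bar{\mb{Q}}_p$-points are crystalline of weights $(a,b)$. Its special fibre is thus contained in $V(\mf{a}_{\sigma}) \subset V(\mf{n})$.
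\newline
\newline
2) Suppose that $\bar{\rho}$ is reducible. An irreducible crystalline representation with $b-a \leq p$ has irreducible reduction (see Th\'eor\`eme 3.2.1 in \cite{be}). So $\Pi$ is a constituent of some $\Pi(\psi_1,\psi_2)$. If this induction is irreducible, Frobenius reciprocity shows that $\psi_1 \otimes \psi_2\varepsilon^{-1}$ restricts to a weight of $V_{a,b}$ on the diagonal subgroup of $K$. If it is reducible, then $\psi_1^2 = \zeta$. Hence the pseudo-characters $x \in X$ have only finitely many restrictions to $I_p$. It follows that $T(g) - \tr\bar{\rho}(g)$ vanishes on $V(\mf{j})$ for every $g \in I_p$.

The primes $\mf{q}$ with $\dim A/\mf{q} \leq 1$ are dense in $V(\mf{j}A)$, so it is enough to show that they lie in $V(\mf{n})$. After extending $\mb{F}$, such a prime is given by a lift $\rho$ of $\bar{\rho}$ to $\mb{F}[[t]]$. On $I_p$ it has the same characteristic polynomials as $\bar{\rho}$. So inertia acts on the semisimplification of $\rho[1/t]$ through two powers of $\omega$, and this semisimplification has abelian image. After a finite extension of $\mb{F}[[t]]$ and a change of basis, $\rho$ is upper triangular. Its two diagonal characters restrict to $\omega^{b'}$ and $\omega^{a'}$ on $I_p$, in this order, and we can choose the integers so that $b'-a' \geq 2$.

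Let $\ty'$ be the crystalline type of weights $(a',b')$, and choose $\psi$ accordingly. Let $\chi_1$ be the universal lift of the first diagonal character of $\bar{\rho}$ which is of the form $\varepsilon^{b'}$ times an unramified character. It takes values in $S = \mc{O}[[v]]$, where $1+v$ is the value at Frobenius of the unramified twist. Put $\chi = \chi_1^2\psi^{-1}$. The Galois cohomology of $S(\chi)$ is computed by a perfect complex, compatibly with base change. Hence there is a linear map
$$\partial : S^n \ra S^h, \qquad h = \dim H^2(G_{\mb{Q}_p},\bar{\chi}) \leq 1,$$
with cokernel $H^2(G_{\mb{Q}_p},S(\chi))$, whose kernel over any artinian $S$-algebra $B$ is the module of cocycles $Z^1(G_{\mb{Q}_p},B(\chi))$. The upper triangular lifts of $\bar{\rho}$ with determinant $\psi$ and first diagonal character of the above form are therefore represented by a completed local ring $R'$ of the scheme $\{\partial = 0\} \subset \mb{A}^n_S$.

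We claim that $R'$ is $\mc{O}$-flat. This is clear if $h=0$. If $h=1$, then by Tate duality the cokernel of $\partial$ modulo $\varpi$ is $\mb{F}[[v]]/((1+v)^2-1)$. So the single equation $\partial$ is non-zero modulo $\varpi$, which proves the claim. Since $b'-a' \geq 2$, all $\bar{\mb{Q}}_p$-points of $R'$ are crystalline. Thus the image of $\Spec R'$ in $\Spec R^{\psi}$ lies in $\Spec R_{\ty'}$. As $\rho$ is a point of $R'$, we get $\mf{q} \in V(\mf{a}_{\ty'})$, and $V(\mf{a}_{\ty'}) \subset V(\mf{n})$ by Theorem \ref{bm}.
\end{proof}

\section{Special fibres}

We can now prove the results announced in the introduction. We treat three families of Hodge types, which correspond to the three choices in 4.2. We write $d = d(\ty)$ and define a number $\lambda$ as follows.
\newline
\newline
(i) The inertial type $\tau$ is fixed, and $\lambda = 1$.
\newline
(ii) The inertial type runs over all supercuspidal types, and $\lambda = 1$.
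\newline
(iii) The inertial type runs over all other types, and $\lambda = \log(d+2)$.
\newline
\newline
The letters $c$ and $C$ denote positive constants, which may change from line to line. They depend only on $\bar{\rho}$, and in case (i) also on $\tau$.

\subsection{The upper bound}

\begin{prop} \label{upper} We have $\mf{n}^{\lceil C\lambda \sqrt{d}\, \rceil} \subset \mf{a}_{\ty}$.
\end{prop}
\begin{proof} Take $\Theta$, $\Gamma$ and $m$ from Proposition \ref{lattice}, and put $M = M(\Theta)$. The estimates of 4.2 and of the beginning of Section 3 give
$$p^m \leq p^{r+1}\sqrt{b-a} \leq C\sqrt{d}, \qquad \nu(\Gamma,m) \leq C\lambda.$$
The generator of $\Theta/\varpi$ is fixed by a conjugate of $\Gamma K_m$, and $G$ acts $\bar{R}^{ps}$-linearly on $\bar{P}$. So there is a surjection of $\bar{R}^{ps}$-modules
$$\bar{P}_{\Gamma K_m} \twoheadrightarrow M/\varpi M.$$

We draw two conclusions from it. The space $\bar{P}_{\Gamma K_m}/\mf{m}$ is dual to $\pi_{\mf{B}}^{\Gamma K_m}$. By Lemma \ref{indep}, Proposition \ref{torus} and Nakayama's lemma, $M/\varpi M$ is generated by $\mu \leq C\lambda$ elements.

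Next, $K_2$ is a uniform group of dimension $4$, so the graded ring of $\mb{F}[[K_2]]$ is a polynomial ring in four variables. Their $p^{m-2}$-th powers vanish in the graded ring of $\mb{F}[K_2/K_m]$. Hence $\mb{F}[K_2/K_m]$ has a filtration of length at most $N = 4p^{m-2}$ with trivial action of $K_2$ on the graded pieces. By right exactness, $\mf{j}^N$ kills $\bar{P}_{K_m} = (\bar{P} \otimes \mb{F}[K_2/K_m])_{K_2}$, and so it kills $M/\varpi M$.

The zeroth Fitting ideal of a module with $\mu$ generators contains the $\mu$-th power of the annihilator, is contained in the annihilator, and commutes with base change. Therefore
$$\mf{j}^{N\mu} \subset \Fitt_{\bar{R}^{ps}}(M/\varpi M) = \Fitt_{R^{ps}}(M)\bar{R}^{ps} \subset \Ann_{R^{ps}}(M)\bar{R}^{ps}.$$
By Corollary \ref{faithful} we obtain $\mf{j}^{N\mu}A \subset \mf{a}_{\ty}$. Since $N\mu \leq C\lambda\sqrt{d}$, the claim follows from Proposition \ref{reduced}.
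\end{proof}

\subsection{The lower bound}

We need two facts from commutative algebra. For a local ring $(B,\mf{m}_B)$ and $0 \neq f \in B$, let $\ord f$ be the largest $i$ with $f \in \mf{m}_B^i$.

\begin{lemm} \label{izumi} Let $B$ be an excellent normal local domain of dimension $2$. There is a constant $C_B$ such that for all non-zero $f \in \mf{m}_B$ and all $N \geq 1$
$$\length B/(f,\mf{m}_B^N) \leq C_B \, N \ord f.$$
\end{lemm}
\begin{proof} The ring $B/f$ is Cohen-Macaulay of dimension one, so its Hilbert function is bounded by its multiplicity $e(B/f)$. Hence the length is at most $N e(B/f)$. By \cite{re1}, we have $e(B/f) = \sum_i d_iv_i(f)$ for finitely many integers $d_i$ and divisorial valuations $v_i$ centred at $\mf{m}_B$, which do not depend on $f$. The completion of $B$ is a domain, so Izumi's theorem in the form proved in \cite{re2} bounds each $v_i(f)$ by a constant multiple of $\ord f$.
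\end{proof}

Let $\mf{n}^{(i)}$ be the set of $f \in A$ which lie in $\mf{p}^iA_{\mf{p}}$ for every minimal prime $\mf{p}$ of $\mf{n}$.

\begin{lemm} \label{symbolic} There is an integer $h \geq 1$ such that $\mf{n}^{(hi)} \subset \mf{n}^i$ for all $i$.
\end{lemm}
\begin{proof} The ring $A$ is excellent and normal, so all its localisations are analytically irreducible. This implies that the symbolic powers and the ordinary powers of $\mf{n}$ define the same topology (see Section 2 of \cite{hkv}). By the main theorem of \cite{sw}, the two filtrations are then linearly equivalent.
\end{proof}

\begin{theo} \label{main} In each of the cases (i), (ii) and (iii) we have
$$\mf{n}^{\lceil C\lambda\sqrt{d}\, \rceil} \subset \mf{a}_{\ty} \subset \mf{n}^{\lfloor c\sqrt{d}/\lambda \rfloor}.$$
\end{theo}
\begin{proof} The first inclusion is Proposition \ref{upper}. Let $N$ be the exponent which appears in it. For the second inclusion we may suppose that $d \geq d_0$, since otherwise the exponent is zero when $c$ is small. Let $f \in \mf{a}_{\ty}$ be non-zero, let $\mf{p}$ be a minimal prime of $\mf{n}$ and put $B = A_{\mf{p}}$. Then $\mf{n}B = \mf{m}_B$, so the proper ideal $\mf{a}_{\ty}B$ contains $(f,\mf{m}_B^N)$. Lemmas \ref{length} and \ref{izumi} give
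$$c_1 d \leq \length (B/\mf{a}_{\ty}B) \leq C_B\, N \ord f.$$
Hence $\ord f \geq c\sqrt{d}/\lambda$ at each of the finitely many primes $\mf{p}$. We conclude by Lemma \ref{symbolic}.
\end{proof}

\subsection{Consequences}

\begin{coro} \label{nilp} Suppose that $d \geq d_0$. Let $e$ be the Hilbert-Samuel multiplicity of $R_{\ty}/\varpi$, and let $n$ be the least integer such that the $n$-th power of its nilradical vanishes. Then
$$c\sqrt{e} \leq n \leq C\lambda\sqrt{e}.$$
\end{coro}
\begin{proof} By Lemma \ref{length}, the nilradical is $\mf{n}/\mf{a}_{\ty}$ and $e$ lies between two constant multiples of $d$. So the upper bound follows from Proposition \ref{upper}. For the lower bound, localise at a minimal prime $\mf{p}$ of $\mf{n}$. As $A_{\mf{p}}$ has dimension $2$, we get $c_1d \leq \length(A_{\mf{p}}/\mf{p}^nA_{\mf{p}}) \leq Cn^2$.
\end{proof}

The crystalline types of weights $(0,k-1)$ fall under case (i), with $d=k-1$. This proves the statement (1) of the introduction. For an admissible $k$, let $R_k$ be the corresponding ring and $\psi_k$ the chosen determinant. The statement (2) takes the following form.

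\begin{coro} \label{lift} Let $B$ be an artinian local $\mb{F}$-algebra with residue field $\mb{F}$ and $\mf{m}_B^j = 0$. Let $\rho_B$ be a lift of $\bar{\rho}$ to $B$ with determinant $\det\bar{\rho}$. For every admissible $k \geq Cj^2$ there are a reduced finite flat local $\mc{O}$-algebra $B'$, a homomorphism $B' \ra B$ and a representation $\rho' : G_{\mb{Q}_p} \ra \GL_2(B')$ with determinant $\psi_k$, such that $\rho'[1/p]$ is crystalline of weights $\{0,k-1\}$ and $\rho' \otimes_{B'} B = \rho_B$. For the universal lift to $B = A/\mf{m}_A^j$, such data exist only if $k \geq cj^2$.
\end{coro}
\begin{proof} If $k \geq Cj^2$, then $\mf{a}_k \subset \mf{m}_A^j$ by Theorem \ref{main}. So the map which classifies $\rho_B$ factors through a map $R_k \ra B$, whose kernel is open. The ring $R_k$ is reduced and $\mc{O}$-flat, hence the kernels of its $\bar{\mb{Q}}_p$-points have zero intersection. By compactness, the intersection of finitely many of them lies in the kernel of $R_k \ra B$. We let $B'$ be the quotient of $R_k$ by this intersection.

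Conversely, if the data exist for $A/\mf{m}_A^j$, then $\mf{a}_k \subset \mf{m}_A^j$. Fix a non-zero $f \in \mf{n}$ and a discrete valuation $v$ of the fraction field of $A$ centred at $\mf{m}_A$. By Proposition \ref{upper} we have $f^{\lceil C\sqrt{k}\, \rceil} \in \mf{m}_A^j$, so $j \leq v(f)\lceil C\sqrt{k}\, \rceil$.
\end{proof}

\section{Concluding remarks}

We end with the questions which our method does not answer, and with a formal global consequence.

\subsection{Principal series types} For principal series types of unbounded conductor we have determined the exponent $1/2$, but we have not removed the logarithm. It comes from the number of orbits of the split torus on $\mb{P}^1(\mb{Z}/p^m)$. We do not know whether Theorem \ref{main} holds with $\lambda = 1$ in case (iii).

\subsection{Global deformation rings} Let $S$ be a complete noetherian local $\mb{F}$-algebra which carries a two-dimensional Galois representation, with constant determinant, of a number field in which $p$ splits completely. Each place $v$ above $p$ gives ideals $\mf{n}_vS$ and $\mf{a}_{k_v}S$. Suppose that $S/\sum_v \mf{n}_vS$ is artinian, which is a condition on the weights at most $p+1$ only. Then Proposition \ref{upper} shows that the maximal ideal of $S/\sum_v \mf{a}_{k_v}S$ has order of nilpotence $O(\max_v \sqrt{k_v})$.

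\subsection{Other local fields} We used the hypothesis that the base field is $\mb{Q}_p$ in Theorem \ref{bm}, in Proposition \ref{torus} and throughout Section 5. We prove nothing for its finite extensions or in higher dimension. An extension of our argument would need a supply of modules supported on all components of the deformation rings, together with a bound for the invariants of a non-split torus on their fibre at the closed point.

\end{document}
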